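\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\A}{\mathcal A}
\newcommand{\E}{\mathcal E}
\newcommand{\K}{\mathcal K}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\PP}{\mathcal P}
\newcommand{\Q}{\mathcal Q}
\newcommand{\bc}{\boldsymbol c}
\newcommand{\bl}{\boldsymbol\ell}
\newcommand{\e}{\mathrm e}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\av}{av}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{Matrix-valued Weyl sums and application to\\
sums of a square and higher powers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
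We show that a sum of powers in which one exponent is $2$, and the
reciprocals of the exponents add up to $1$, takes $\gg x/(\log x)^C$ values
not exceeding $x$. No other condition on the exponents is required. The main
tool is a square-root estimate, sharp up to a power of the logarithm, for the
moments of order less than $k+1$ of a Weyl sum of degree $k$ over integers
with closely spaced prime factors. It is proved by an induction over
matrix-valued exponential sums.

\medskip\noindent
\textbf{Keywords:} sums of powers, Weyl sums, diagonal behaviour, Schatten
norms, Erd\H os--Hooley $\Delta$-function.

\smallskip\noindent
\textbf{2020 Mathematics Subject Classification:} primary 11P05; secondary
11L15, 11N25, 11P55.
\end{abstract}

\section{Introduction}

Let $\bc=(c_0,\dots,c_t)$ and $\bl=(\ell_0,\dots,\ell_t)$ be vectors of
positive integers, with $2\le\ell_0\le\dots\le\ell_t$. We denote by
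$V_0(x;\bc,\bl)$ the number of integers $n\le x$ that can be written as
\begin{equation}\label{rep}
n=\sum_{0\le j\le t}c_jm_j^{\ell_j}\qquad(m_0,\dots,m_t\ge1).
\end{equation}
The critical case is $\sum_j1/\ell_j=1$, when the number of representations
has mean value of order~$1$. For $t\ge2$ one then expects
$V_0(x;\bc,\bl)\asymp x$.

Lower bounds close to this are known for certain vectors with $\ell_0=2$.
Hooley \cite{Ho79} treated $\bl=(2,4,4)$ by means of the function $\Delta$
that now bears his name and that of Erd\H os. His work was continued by
Tenenbaum \cite{Te86}, by Robert \cite{Ro}, who also dealt with $(2,3,6)$, and
by Koukoulopoulos and Tao \cite{KT}. La Bret\`eche and Tenenbaum
\cite[th.~1.1]{BT} obtained
\begin{equation}\label{BTbound}
V_0(x;\bc,\bl)\gg x/(\log\log x)^{5/2}
\end{equation}
for an infinite family of vectors. They need $\ell_1\in\{3,4\}$, and the
exponents must grow quickly: apart from a final block of at most three equal
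exponents, each $1/\ell_j$ is at least the sum of all those that follow.

These restrictions come from the solutions of
$\sum_jc_jm_j^{\ell_j}=\sum_jc_jn_j^{\ell_j}$ with $m_0=n_0$, about which the
$\Delta$-function says nothing. For $\bl=(2,k,\dots,k)$ with $k=2t$, one has to
show that equal sums of $k/2$ $k$th powers are essentially no more numerous
than the trivial ones. The determinant method gives such a statement for $t$
summands when $k\ge(2t-1)^{4t}$ (Salberger and Wooley \cite{SW}). The theory
of smooth Weyl sums of Vaughan \cite{Va} and Wooley \cite{Wo92,Wo93} applies
to $t=k/2$, but loses a power of $x$: for large $k$ it leads to
$V_0(x;\bc,\bl)\gg x^{0.932}$.

We prove that the exponent $1$ is correct for every critical vector containing
a square.

\begin{theorem}\label{main}
Let $t\ge2$, $\ell_0=2$ and $\sum_{1\le j\le t}1/\ell_j=\frac12$. There is a
constant $C=C(\bl)$ such that, for every $\bc$ and all large $x$,
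\[
V_0(x;\bc,\bl)\gg x/(\log x)^{C}.
\]
\end{theorem}

This applies, for instance, to
\[
(2,6,6,6),\quad(2,5,5,10),\quad(2,4,12,12,12),\quad(2,5,6,12,20),\quad
(2,2t,\dots,2t)\ \ (t\ge4),
\]
none of which is covered by \cite{BT}. We do not reach the conjectured order
$x$, and for the vectors treated in \cite{BT} the bound \eqref{BTbound} remains
the better one. Critical vectors without a square, such as $(3,3,3)$, lie
outside the scope of our method. Below the critical line, however, no square
is needed.

\begin{theorem}\label{sub}
Assume that $\ell_0\ge3$ and $\sum_{0\le j\le t}1/(\ell_j+1)<\frac12$, and put
$\delta:=\sum_{0\le j\le t}1/\ell_j$. There is a constant $C=C(\bl)$ such that,
for every $\bc$ and all large $x$,
\[
x^{\delta}/(\log x)^{C}\ll V_0(x;\bc,\bl)\le x^{\delta}.
\]
In particular, if $h\le k/2$, then $\gg x^{h/k}/(\log x)^C$ integers up to $x$
are sums of $h$ positive $k$th powers.
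\end{theorem}

As usual, we start from the Cauchy--Schwarz inequality. If $r^*(n)$ counts the
representations \eqref{rep} in which each $m_j$ belongs to a prescribed set,
then
\begin{equation}\label{CS}
\Big(\sum_{n\le x}r^*(n)\Big)^2\le V_0(x;\bc,\bl)\sum_{n\le x}r^*(n)^2 .
\end{equation}
The sets are furnished by a moment estimate for Weyl sums, stated in
Section~3.

\section{Notation}

We write $\e(\alpha):=\e^{2\pi i\alpha}$, and $p,p'$ denote primes. For sets of
integers, $\A\mathcal B$ is the set of products $ab$ with $a\in\A$,
$b\in\mathcal B$. An empty product of sets equals $\{1\}$.

Let $k\ge4$ be an integer and $s$ a real number with $2\le s<(k+1)/2$. Given
$\eta\in\,]0,\frac12]$, a large number $y$ and an integer $J\ge1$, put
\[
y_j:=y^{(1+\eta)^{j-1}}\quad(1\le j\le J+1),\qquad
\PP_j:=\{p:\ y_j<p\le y_{j+1}\}\quad(1\le j\le J).
\]
We always assume that
\begin{equation}\label{size}
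\log y_{J+1}\le\sqrt y .
\end{equation}
Let $\E$ be the set of divisors of the elements of $\PP_1\cdots\PP_J$. Its
members are squarefree and do not exceed $E:=y_2\cdots y_{J+1}$. By
\eqref{size} and Mertens' formula,
\begin{equation}\label{basic}
J\ll\log y,\qquad\log E\ll\sqrt y,\qquad
\sum_{p\in\PP_j}\frac1p\le1\quad(1\le j\le J).
\end{equation}
Here and in Section~4, constants may depend on $k,s,\eta$ only. The notation
$A\lesssim B$ means that $A\le y^CB$ for such a constant $C$. Thus
$k^J\lesssim1$ and $\log E\lesssim1$.

The mean value of a periodic function on $\mathbb R$ is denoted by $\av$. It is
unchanged by translations and dilations of the variable. For a periodic
function $F$ with values in rectangular complex matrices, we set
\[
\|F\|_r:=\big\{\av\tr\,(F^*F)^{r/2}\big\}^{1/r}\qquad(1\le r<\infty),
\]
and $\|F\|_\infty$ is the essential supremum of the operator norm of
$F(\alpha)$.

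Let $\A,\M,\N$ be subsets of $\E$ such that elements taken from two different
sets are always coprime. Let $U(\M)$ be the set of those
$u\in\mathbb Q/\mathbb Z$ whose order is $m^k$ for some $m\in\M$. For
$(a,m,n)\in\A\times\M\times\N$, there is a unique pair
$(u,v)\in U(\M)\times U(\N)$ such that
\begin{equation}\label{labels}
(a/mn)^k\equiv u+v\pmod 1 ,
\end{equation}
and $u,v$ have orders $m^k,n^k$. We say that $(a,m,n)$ lies in row $u$ and
column $v$. The matrix $F=F(\A,\M,\N)$, indexed by $U(\M)\times U(\N)$, is
defined by
\begin{equation}\label{defF}
F_{uv}(\alpha):=\sum_{(a,m,n)\text{ satisfying }\eqref{labels}}
\frac{\e\big(\alpha(a/mn)^k\big)}{\sqrt{amn}}\cdot
\end{equation}
If one of the three sets is empty, all norms of $F$ are $0$. Exchanging $\M$
and $\N$ transposes $F$, and so preserves its norms. Distinct triples $(a,m,n)$
give distinct frequencies, whence
\begin{equation}\label{L2}
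\|F\|_2^2=\sum_{a,m,n}\frac1{amn}\lesssim1 .
\end{equation}
When $\M=\N=\{1\}$, the matrix $F$ is an ordinary weighted Weyl sum.

\section{Statement of results}

Our main estimate is the following.

\begin{theorem}\label{moment}
Let $k\ge4$ and $2\le s<(k+1)/2$. There exist $\eta\in\,]0,\frac12]$, $C>0$ and
$y_0$, depending only on $k$ and $s$, such that, for $y\ge y_0$ and $J\ge 1$
satisfying \eqref{size},
\[
\int_0^1\bigg|\sum_{a\in\PP_1\cdots\PP_J}
\frac{\e(\alpha a^k)}{\sqrt a}\bigg|^{2s}\,\mathrm d\alpha\le y^{C}.
\]
\end{theorem}

\begin{corollary}\label{sets}
Let $k\ge4$ and $2\le s<(k+1)/2$. There is a constant $C=C(k,s)$ such that,
for every large $P$, some set of integers $\A\subset[1,P]$ satisfies
\[
|\A|\gg\frac P{(\log P)^{C}},\qquad
\int_0^1\Big|\sum_{a\in\A}\e(\alpha a^k)\Big|^{2s}\,\mathrm d\alpha
\ll P^s(\log P)^C.
\]
\end{corollary}

\noindent\emph{Remarks.} (i) The last integral is at least $|\A|^s$, so the
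bound is optimal up to the power of the logarithm. For smooth Weyl sums, Wooley
\cite{Wo94} obtained exponents close to $s$ when $s$ is small compared with
$\sqrt k$.

(ii) The proof builds on Vaughan's iterative method \cite{Va}. There,
H\"older's inequality makes all variables but two divisible by a prime $p$, and
the remaining two are then linked by a congruence modulo $p^k$. The diagonal
solutions satisfy this congruence for free, which limits the gain. The new
point is to arrange the variables along a cycle and to impose two interlaced
systems of congruences: one links the pairs $(1,2),(3,4),\dots$ and the other
the pairs $(2,3),(4,5),\dots$. No diagonal solution with $s$ free variables
satisfies both systems for free. Counts of this kind are traces of powers of a
matrix, which explains \eqref{defF}.

(iii) Chow and Dietmann \cite{CD}, followed by Davidson \cite{Da}, recently
used products of primes from disjoint intervals, together with Gram matrices on
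the fibres of $\alpha\mapsto m^k\alpha$, to prove that $G(k)\ll k$. Their new
estimates concern moments of higher order. Moment inequalities for Fourier
series with matrix coefficients have been studied by Harcharras \cite{Ha}. The
integers of $\PP_1\cdots\PP_J$ are akin to Tenenbaum's integers with dense
divisors \cite{Te86b}.

\section{Proof of Theorem \ref{moment}}

We use three standard facts about the norms $\|\cdot\|_r$: the triangle
inequality, H\"older's inequality and the Riesz--Thorin interpolation theorem
(see \cite{PX}). We also need the Lieb--Thirring inequality (see \cite{Ar}):
for positive semi-definite matrices $A,B$ of the same size,
\begin{equation}\label{LT}
\tr\,(B^{1/2}AB^{1/2})^r\le\tr(A^rB^r)\qquad(r\ge1).
\end{equation}

Put
\[
\kappa:=\frac{k+1}2,\qquad\beta:=\frac{s-1}{2s},\qquad\vartheta:=\frac1{s-1}\cdot
\]
The hypothesis $s<\kappa$ means that $(s-1)/2<\kappa\beta$. We may therefore
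fix $\gamma\in\,]0,1/(4s)]$, and then $\eta>0$, so that
\begin{equation}\label{param}
\lambda:=(s-1)(\tfrac12+2\gamma)+\gamma\le\kappa\beta(1-\eta),
\qquad\kappa\eta\le\tfrac12\gamma .
\end{equation}

We begin with bounds that use no cancellation. For $F=F(\A,\M,\N)$, let $d(F)$
be the largest number of triples $(a,m,n)$ lying in one row, and let $w(F)$ be
the largest value of $\sum1/amn$ over the triples lying in one column.

\begin{lemma}\label{trivial}
Let $A,M,N\ge1$, and assume that $\A\subset[A,A^{1+\eta}]$,
$\M\subset[M,M^{1+\eta}]$, $\N\subset[N,N^{1+\eta}]$. Then
\[
w(F)\lesssim\frac1{AMN}+\frac1{N^{k+1}},\qquad
d(F)\lesssim1+\frac{(AN)^{1+\eta}}{M^k},\qquad
\|F\|_{2s}\lesssim\{d(F)w(F)\}^{\beta}.
\]
\end{lemma}

\begin{proof}
For any integers $\varrho$ and $q\ge1$, the number of pairs of coprime positive
integers $a\le A'$, $m\le M'$ with $a\equiv\varrho m\pmod q$ is at most
\begin{equation}\label{lattice}
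1+2A'M'/q.
\end{equation}
Indeed, these points lie on distinct rays from the origin, and we may order
them by slope. The triangles formed by the origin and two consecutive points
have disjoint interiors, have area at least $q/2$, and lie in
$[0,A']\times[0,M']$.

A column $v=h/n^k$, with $(h,n)=1$, determines $n$. By \eqref{labels}, its
triples satisfy $a^k\equiv hm^k\pmod{n^k}$. The units modulo an odd prime power
form a cyclic group, and $n$ has at most $J$ prime factors. Hence
$a\equiv\varrho m\pmod{n^k}$ for one of at most $k^J$ classes $\varrho$. Split
the ranges of $a$ and $m$ into $O(\log E)$ dyadic intervals each. By
\eqref{lattice}, each class and each pair of intervals contribute
$\ll1/(AM)+1/n^k$ to $\sum1/am$. This proves the first estimate.

Similarly, a row determines $m$ and confines $(a,n)$ to at most $k^J$
congruences $a\equiv\varrho n\pmod{m^k}$. So the second estimate follows from
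\eqref{lattice}.

Finally, the Cauchy--Schwarz inequality applied in each row gives
$\|F\|_\infty^2\le d(F)w(F)$. Since
$\|F\|_{2s}^{2s}\le\|F\|_2^2\|F\|_\infty^{2s-2}$, the third estimate follows
from \eqref{L2}.
\end{proof}

In the next three lemmas we fix $j\le J$ and a matrix $G=F(\A,\M,\N)$ such that
no element of $\A\cup\M\cup\N$ has a prime factor in $\PP_j$. For $p\in\PP_j$,
multiplication by $p^k$ permutes $U(\M)$ and $U(\N)$, so we may define a matrix
$G_p$ by
\[
(G_p)_{p^ku,\,p^kv}(\alpha):=G_{uv}(p^k\alpha).
\]
For $\Q\subset\PP_j$, and for disjoint subsets $\Q',\Q''$ of $\PP_j$, we write
\begin{equation}\label{FQ}
F_\Q:=F(\Q\A,\M,\N)=\sum_{p\in\Q}\frac{G_p}{\sqrt p},\qquad
F_{\Q',\Q''}:=F(\Q'\A,\M,\Q''\N).
\end{equation}
The first of these lemmas deals with the diagonal part of $F_\Q^*F_\Q$.

\begin{lemma}\label{diag}
There is a constant $C$ such that, for all $\Q\subset\PP_j$,
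\[
\Big\|\sum_{p\in\Q}\frac{G_p^*G_p}p\Big\|_s
\ll y^Cw(G)^{2\beta}+y_j^{-1/(2s)}\|G\|_{2s}^2 .
\]
\end{lemma}

\begin{proof}
Let $\K$ be the space of bounded measurable matrix functions $K$, indexed by
$U(\N)\times U(\N)$, such that
\[
K_{vv'}(\alpha+1)=\e(v'-v)K_{vv'}(\alpha).
\]
These functions are periodic, and $K(\alpha+1)$ is unitarily equivalent to
$K(\alpha)$. Restriction to $[0,1[$ therefore identifies $\K$, isometrically
for every norm $\|\cdot\|_r$, with the space of all bounded measurable matrix
functions on $[0,1[$. In particular, interpolation is available on $\K$. For
$p\in\PP_j$, the formula
\[
(\sigma_pK)_{p^kv,\,p^kv'}(\alpha):=K_{vv'}(p^k\alpha)
\]
defines a map $\sigma_p:\K\to\K$ which preserves all these norms. We have
$G^*G\in\K$ and $G_p^*G_p=\sigma_p(G^*G)$. Moreover, $\av K$ is a diagonal
matrix for every $K\in\K$, and hence belongs to $\K$.

Let $\psi\in L^1(\mathbb R)$ be the de la Vall\'ee Poussin kernel whose Fourier
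transform takes values in $[0,1]$, equals $1$ on $[-E^k,E^k]$, and vanishes
outside $[-2E^k,2E^k]$. Its $L^1$ norm is at most $3$. Consider the linear
operator on $\K$ given by
\[
LK:=\sum_{p\in\Q}\frac1p\,\sigma_p(\psi*K-\av K).
\]
By \eqref{basic}, $\|LK\|_\infty\le4\|K\|_\infty$.

The frequencies of $\psi*K-\av K$ are non-zero rational numbers of absolute
value at most $2E^k$, and their denominators divide $(nn')^k$ for some
$n,n'\in\N$. So each frequency of the $p$th summand of $LK$ has a non-zero
numerator, divisible by $p$ and at most $2E^{4k}$ in absolute value. A given
frequency thus occurs for $O(\log E)$ primes $p$. By Parseval's identity, the
Cauchy--Schwarz inequality and \eqref{basic},
\[
\|LK\|_2^2\ll\log E\sum_{p\in\Q}\frac{\|K\|_2^2}{p^2}\ll y_j^{-1/2}\|K\|_2^2 .
\]
Since $s\ge2$, interpolation yields $\|LK\|_s\ll y_j^{-1/(2s)}\|K\|_s$.

Now take $K=G^*G$. Then $\psi*K=K$, so that
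\[
\sum_{p\in\Q}\frac{G_p^*G_p}p=LK+\sum_{p\in\Q}\frac{\sigma_p(\av K)}p\cdot
\]
The diagonal entries of $\av K$ lie in $[0,w(G)]$, and their sum is
$\lesssim1$ by \eqref{L2}. Hence
$\|\av K\|_s\lesssim w(G)^{1-1/s}=w(G)^{2\beta}$. As $\|K\|_s=\|G\|_{2s}^2$, the
lemma follows.
\end{proof}

The following identity is the key to the induction. It moves a prime from the
numerators of the frequencies to their denominators.

\begin{lemma}\label{transfer}
Let $\Q',\Q''$ be disjoint subsets of $\PP_j$. Put $H:=F_{\Q'}$,
$\widetilde H:=F_{\Q',\Q''}$, and
\[
I_p:=\av\tr\big\{HH^*(G_pG_p^*)^{s-1}\big\}\qquad(p\in\Q'').
\]
Then
\[
\sum_{p\in\Q''}\frac{I_p}p
=\av\tr\big\{\widetilde H\widetilde H^*(GG^*)^{s-1}\big\}
\le\|\widetilde H\|_{2s}^2\,\|G\|_{2s}^{2s-2}.
\]
\end{lemma}

\begin{proof}
The inequality is H\"older's. To prove the identity, put $B:=(GG^*)^{s-1}$. By
\eqref{labels}, $G(\alpha+1)=D_1G(\alpha)D_2$, where $D_1,D_2$ are the diagonal
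unitary matrices with entries $\e(u)$ and $\e(v)$. Hence
$B(\alpha+1)=D_1B(\alpha)D_1^*$, that is,
\begin{equation}\label{quasi}
B_{u'u}(\alpha+1)=\e(u'-u)B_{u'u}(\alpha).
\end{equation}

Fix $p\in\Q''$. Let $\zeta$ run through the numbers $(a/mpn)^k$ with
$(a,m,n)\in\Q'\A\times\M\times\N$, and put $b_\zeta:=(ampn)^{-1/2}$. Write
$\zeta\equiv u+v\pmod1$, where $u$ has order $m^k$ and $v$ has order $(pn)^k$.
This is possible because $p\nmid a$. Thus $b_\zeta\,\e(\alpha\zeta)$ is a term
of $\widetilde H$, in row $u$ and column $v$. The terms of $H$ are exactly the
functions $\sqrt p\,b_\zeta\,\e(\alpha p^k\zeta)$, in row $p^ku$ and column
$p^kv$. The entry of $(G_pG_p^*)^{s-1}$ with indices $p^ku',p^ku$ is
$B_{u'u}(p^k\alpha)$. Expanding the trace and replacing $\alpha$ by
$\alpha/p^k$, we get
\[
\frac{I_p}p=\sum_{\substack{\zeta,\zeta'\\p^kv=p^kv'}}b_\zeta b_{\zeta'}
\av\big\{\e(\alpha(\zeta-\zeta'))B_{u'u}(\alpha)\big\},
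\]
where $u',v'$ are attached to $\zeta'$.

By \eqref{quasi}, the function in braces is multiplied by $\e(v-v')$ when
$\alpha$ is increased by $1$. Its mean value therefore vanishes unless $v=v'$,
and the condition $p^kv=p^kv'$ may be replaced by $v=v'$. The resulting sum is
the contribution to $\av\tr(\widetilde H\widetilde H^*B)$ of those columns of
$\widetilde H$ whose order is divisible by $p$. Every column belongs in this
way to exactly one $p\in\Q''$, so it remains to sum over $p$.
\end{proof}

We now combine the last two lemmas.

\begin{lemma}\label{step}
Let $\widetilde\Phi$ be the maximum of $\|F_{\Q',\Q''}\|_{2s}$ over all pairs of
disjoint subsets of $\PP_j$. There is a constant $C$ such that
\[
\|F_{\PP_j}\|_{2s}\ll y^Cw(G)^\beta
+y_j^{-\gamma}\big\{\|G\|_{2s}+y_j^{\lambda}\widetilde\Phi\big\}.
\]
\end{lemma}

\begin{proof}
Choose $\Q\subset\PP_j$ so that $\Phi:=\|F_\Q\|_{2s}$ is maximal. It suffices
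to bound $\Phi$. We use the decoupling device of Bourgain and Tzafriri
\cite{BTz}. By \eqref{FQ}, the matrix
\[
F_\Q^*F_\Q-\sum_{p\in\Q}\frac{G_p^*G_p}p
=\sum_{\substack{p,p'\in\Q\\p\ne p'}}\frac{G_{p'}^*G_p}{\sqrt{pp'}}
\]
is the average of $4F_{\Q'}^*F_{\Q''}$ over the $2^{|\Q|}$ ordered partitions
$\Q=\Q'\cup\Q''$. For a suitable partition, and with the notation of
Lemma~\ref{transfer}, we thus have
\begin{equation}\label{split}
\Phi^2\le\Big\|\sum_{p\in\Q}\frac{G_p^*G_p}p\Big\|_s
+4\sum_{p\in\Q''}\frac{\|H^*G_p\|_s}{\sqrt p}\cdot
\end{equation}

Fix $p\in\Q''$ and $\alpha$. Let $\mu_i$ and $\nu_h$ be the eigenvalues of
$HH^*$ and $G_pG_p^*$, with orthonormal eigenbases $(\mathbf e_i)$ and
$(\mathbf f_h)$, and put $\pi_{ih}:=|\langle\mathbf e_i,\mathbf f_h\rangle|^2$.
The matrices $G_p^*HH^*G_p$ and $(G_pG_p^*)^{1/2}HH^*(G_pG_p^*)^{1/2}$ have the
same non-zero eigenvalues. By \eqref{LT} with $r=s/2$, and then H\"older's
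inequality with $\varrho:=s\vartheta/2\le1$,
\[
\tr\,(G_p^*HH^*G_p)^{s/2}\le\sum_{i,h}\pi_{ih}(\mu_i\nu_h)^{s/2}
\le\Big(\sum_{i,h}\pi_{ih}\mu_i\nu_h^{s-1}\Big)^{\varrho}
\Big(\sum_i\mu_i^s\Big)^{1-\varrho}.
\]
The last two sums have mean values $I_p$ and $\|H\|_{2s}^{2s}\le\Phi^{2s}$.
Since $2(1-\varrho)=1-\vartheta$, averaging over $\alpha$ with H\"older's
inequality gives
\[
\|H^*G_p\|_s\le I_p^{\vartheta/2}\,\Phi^{1-\vartheta}.
\]
By \eqref{basic}, concavity, and Lemma~\ref{transfer}, the last sum in
\eqref{split} is therefore at most
\[
y_{j+1}^{1/2}\,\Phi^{1-\vartheta}\Big(\sum_{p\in\Q''}\frac{I_p}p\Big)^{\vartheta/2}
\le y_{j+1}^{1/2}\,\Phi^{1-\vartheta}\,\widetilde\Phi^{\vartheta}\,\|G\|_{2s}.
\]
By \eqref{param}, we have
$y_{j+1}^{1/2}\le y_j^{1/2+\gamma}=y_j^{-\gamma+(\lambda-\gamma)\vartheta}$.
Put $R:=y_j^{-\gamma}\{\|G\|_{2s}+y_j^\lambda\widetilde\Phi\}$. Inserting
Lemma~\ref{diag} into \eqref{split}, and recalling that $2\gamma\le1/(2s)$, we
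obtain
\[
\Phi^2\ll y^Cw(G)^{2\beta}+R^2+\Phi^{1-\vartheta}R^{1+\vartheta}.
\]
This implies $\Phi\ll y^{C/2}w(G)^\beta+R$, as required.
\end{proof}

We can now complete the proof of Theorem~\ref{moment}. We apply
Lemma~\ref{step} to $\PP_1,\PP_2,\dots$ in turn, each time placing the new
denominator on the side where the denominators are smaller.

Let $1\le j\le J+1$. Choose disjoint subsets $\mathcal I_1,\mathcal I_2$ of
$\{1,\dots,j-1\}$ and, for each $i\in\mathcal I_1\cup\mathcal I_2$, disjoint
subsets $\Q_i',\Q_i''$ of $\PP_i$. To these data we attach the matrix
\[
F=F\Big(\prod_{i\in\mathcal I_1\cup\mathcal I_2}\Q_i'\prod_{j\le i\le J}\PP_i,\
\prod_{i\in\mathcal I_1}\Q_i'',\ \prod_{i\in\mathcal I_2}\Q_i''\Big)
\]
and the numbers
\[
M:=\prod_{i\in\mathcal I_1}y_i,\qquad N:=\prod_{i\in\mathcal I_2}y_i,\qquad
D:=MN,\qquad X_j:=\prod_{j\le i\le J}y_i .
\]
The data are called \emph{admissible of level $j$} if
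\begin{equation}\label{adm}
\max(M/N,N/M)\le y_j,\qquad D^{\kappa-2}\le X_j\,y_j^{\kappa}.
\end{equation}
Let $\Psi_j$ be the maximum of $D^\lambda\|F\|_{2s}$ over admissible data of
level $j$. The integral in Theorem~\ref{moment} equals $\Psi_1^{2s}$.

Consider admissible data of level $j$. Lemma~\ref{trivial} applies with
$A=DX_j$. The first condition in \eqref{adm} gives $\min(M,N)^2\ge D/y_j$.
Together with the second condition, this yields
\begin{equation}\label{wbound}
w(F)\lesssim\frac1{D^2X_j}+\frac1{N^{2\kappa}}\lesssim\Big(\frac{y_j}D\Big)^{\kappa}.
\end{equation}

Assume first that $D^{\kappa-2}\ge X_j$. This is always the case when $j=J+1$.
Then $AN\le D^\kappa/M$, and so
\[
d(F)\lesssim1+D^{\kappa(1+\eta)}/M^{2\kappa}\lesssim D^{\kappa\eta}y_j^\kappa .
\]
By Lemma~\ref{trivial}, \eqref{wbound}, \eqref{param} and the inequality
$\beta<\frac12$, it follows that
\begin{equation}\label{end}
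D^\lambda\|F\|_{2s}\lesssim D^{\lambda-\kappa\beta(1-\eta)}y_j^{2\kappa\beta}
\le y_j^\kappa .
\end{equation}

Assume next that $D^{\kappa-2}<X_j$, so that $j\le J$. Transposing $F$ if
necessary, we may suppose that $N\le M$. We have $F=F_{\PP_j}$ in the notation
of \eqref{FQ}, where $G$ is the matrix attached to the same data at level
$j+1$. These data are admissible of level $j+1$, because
$D^{\kappa-2}<X_{j+1}y_j$. Each matrix $F_{\Q',\Q''}$ is attached to data of
level $j+1$ in which $j$ has been added to $\mathcal I_2$, so that $(M,N,D)$
becomes $(M,Ny_j,Dy_j)$. These data are admissible too, since
\[
1\le Ny_j/M\le y_j,\qquad(Dy_j)^{\kappa-2}<X_{j+1}y_j^{\kappa-1}.
\]
Hence $D^\lambda\|G\|_{2s}\le\Psi_{j+1}$ and
$(Dy_j)^\lambda\widetilde\Phi\le\Psi_{j+1}$. Moreover, \eqref{wbound} applied to
$G$ gives $D^\lambda w(G)^\beta\lesssim y_{j+1}^{\kappa\beta}\le y_j^\kappa$.
Lemma~\ref{step} now bounds $D^\lambda\|F\|_{2s}$.

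Taking both cases together, we have found constants $C_0,C_1$ such that
\[
\Psi_{J+1}\le y^{C_1}y_{J+1}^\kappa,\qquad
\Psi_j\le y^{C_1}y_j^\kappa+C_0\,y_j^{-\gamma}\Psi_{j+1}\quad(1\le j\le J).
\]
By \eqref{param}, $y_j^{-\gamma}y_{j+1}^\kappa\le y^{-\gamma/2}y_j^\kappa$. If
$y^{\gamma/2}\ge2C_0$, a descending induction therefore gives
$\Psi_j\le2y^{C_1}y_j^\kappa$ for all $j$. In particular
$\Psi_1\le2y^{C_1+\kappa}$, which proves Theorem~\ref{moment}.\qed

\section{Proof of Theorems \ref{main} and \ref{sub}}

\subsection{Statement}

Both theorems rest on the following consequence of Corollary~\ref{sets}.

\begin{proposition}\label{energy}
Let $\ell_1,\dots,\ell_t\ge3$ satisfy $\sum_{1\le j\le t}1/(\ell_j+1)<\frac12$.
There is a constant $C$, depending only on the $\ell_j$, with the following
property. For all large $P_1,\dots,P_t\le x$, there are sets of integers
$\A_j\subset[1,P_j]$ with $|\A_j|\gg P_j/(\log x)^C$ such that, for any
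positive integers $c_j$, the equation
\[
\sum_{1\le j\le t}c_jm_j^{\ell_j}=\sum_{1\le j\le t}c_jn_j^{\ell_j}
\qquad(m_j,n_j\in\A_j)
\]
has $\ll P_1\cdots P_t(\log x)^C$ solutions.
\end{proposition}

\subsection{A lemma from the literature}

The first assertion below is due to Hooley \cite{Ho63}. The second is a special
case of \cite[prop.~5.1]{BT}, and rests on the mean value of the
$\Delta$-function.

\begin{lemma}\label{lit}
{\rm(i)} We have
$\int_0^1\big|\sum_{a\le P}\e(\alpha a^3)\big|^4\,\mathrm d\alpha\ll P^2$.

{\rm(ii)} Under the hypotheses of Theorem~\ref{main}, the number of solutions in
positive integers of
\[
\sum_{0\le j\le t}c_jm_j^{\ell_j}=\sum_{0\le j\le t}c_jn_j^{\ell_j}\le x,
\qquad m_0\ne n_0,
\]
is $\ll x(\log\log x)^{5/2}$.
\end{lemma}

\subsection{Proof of Corollary \ref{sets} and Proposition \ref{energy}}

Let $\eta$ be as in Theorem~\ref{moment}. We have
$y_1\cdots y_{J-1}y_J^{1+\eta/2}=y^{\tau_J}$, where $\tau_J$ does not depend on
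$y$ and $\tau_{J+1}/\tau_J\to1+\eta<2$ as $J\to\infty$. For large $P$, we can
therefore choose $J\ge2$ and $y\in[(\log P)^2,(\log P)^4]$ such that
\[
P=Wy_J^{1+\eta/2},\qquad\text{where}\quad W:=y_1\cdots y_{J-1}\le y_J^{1/\eta}.
\]
Since $y_{J+1}\le y_{J-1}y_J\le P$, condition \eqref{size} holds. Put
$\A:=\PP_1\cdots\PP_J\cap[1,P]$.

Let $b=p_1\cdots p_{J-1}$, where $p_j$ is a prime in
$]y_j,y_j^{1+\eta^2/4}]$. Then $W\le b\le Wy_J^{\eta/4}$, whence
$y_J^{1+\eta/4}\le P/b\le y_{J+1}$. So there are $\gg P/(b\log P)$ primes
$p\in\PP_J$ with $bp\le P$. By Mertens' formula, $\sum_b1/b\ge(\eta^2/5)^J$. As
$J\ll\log\log P$, we obtain $|\A|\gg P/(\log P)^C$.

Next, we have
\[
\sum_{a\in\A}\e(\alpha a^k)=\int_0^P
\sum_{\substack{a\in\PP_1\cdots\PP_J\\z<a\le P}}
\frac{\e(\alpha a^k)}{\sqrt a}\,\frac{\mathrm dz}{2\sqrt z}\cdot
\]
By the theorem of M.~Riesz, the partial sum operators of Fourier series are
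uniformly bounded on $L^{2s}(\mathbb R/\mathbb Z)$. Theorem~\ref{moment} thus
shows that the inner sum has $L^{2s}$ norm at most $(\log P)^{O(1)}$, uniformly
in $z$. Corollary~\ref{sets} follows by Minkowski's inequality.

We turn to Proposition~\ref{energy}. Put $s_j:=2$ if $\ell_j=3$, and choose
$s_j\in[2,(\ell_j+1)/2[$ if $\ell_j\ge4$. By hypothesis, this can be done with
$\sum_j1/s_j\le1$. If $\ell_j=3$, let $\A_j$ consist of all integers in
$[1,P_j]$. Otherwise, let $\A_j$ be the set given by Corollary~\ref{sets} for
$(k,s,P)=(\ell_j,s_j,P_j)$. Write
$f_j(\alpha):=\sum_{a\in\A_j}\e(\alpha a^{\ell_j})$. By H\"older's inequality,
Corollary~\ref{sets} and Lemma~\ref{lit}(i), the number of solutions is
\[
\int_0^1\prod_{1\le j\le t}|f_j(c_j\alpha)|^2\,\mathrm d\alpha
\le\prod_{1\le j\le t}\|f_j\|_{2s_j}^2\ll P_1\cdots P_t(\log x)^C.
\]
This completes the proof.\qed

\subsection{Completion of the proofs}

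Put $P_j:=\{x/((t+1)c_j)\}^{1/\ell_j}$ for $0\le j\le t$. Below, $C$ depends
only on $\bl$.

Under the hypotheses of Theorem~\ref{main}, we have $\ell_j\ge3$ for $j\ge1$
because $t\ge2$, and $\sum_{1\le j\le t}1/(\ell_j+1)<\frac12$. Let
$\A_1,\dots,\A_t$ be given by Proposition~\ref{energy}, and let $r^*(n)$ count
the representations \eqref{rep} with $m_0\le P_0$ and $m_j\in\A_j$ for
$1\le j\le t$. Then $r^*$ is supported on $[1,x]$. Since
$P_0\cdots P_t\asymp x$, we have
\[
\sum_{n\le x}r^*(n)\gg x/(\log x)^{tC}.
\]
In the sum $\sum_nr^*(n)^2$, the pairs of representations with $m_0=n_0$
contribute $\ll x(\log x)^C$ by Proposition~\ref{energy}. The other pairs
contribute $\ll x(\log\log x)^{5/2}$ by Lemma~\ref{lit}(ii). Theorem~\ref{main}
now follows from \eqref{CS}.

Under the hypotheses of Theorem~\ref{sub}, we apply Proposition~\ref{energy} to
all $t+1$ exponents, and let $r^*(n)$ count the representations with
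$m_j\in\A_j$ for $0\le j\le t$. Then
\[
\sum_{n\le x}r^*(n)\gg x^\delta/(\log x)^{(t+1)C},\qquad
\sum_{n\le x}r^*(n)^2\ll x^\delta(\log x)^C,
\]
and \eqref{CS} gives the lower bound. The upper bound holds because each $m_j$
is at most $x^{1/\ell_j}$.\qed

\end{document}
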